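\documentclass[12pt,a4paper]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title{Peakon resolution for the stochastic Camassa-Holm equation with
convection type noise\footnote{\textbf{Mathematics Subject Classification
(2020).} Primary 60H15; Secondary 35B40, 35C08, 35R60, 37K40, 76B15.
\textbf{Keywords.} Stochastic Camassa-Holm equation, peakons, soliton
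resolution, Crisan-Holm conjecture, interaction estimate, determinantal
point process.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the long-time behaviour of the Camassa-Holm equation on the line
driven by a space-dependent convection (Lie transport) noise. The initial
momentum is non-negative and compactly supported, and neither it nor the
noise is assumed small. Almost surely, outside a set of times of finite
measure, the solution is a train of widely separated peakons plus a remainder
of $H^1$ norm at most $\exp(C\sqrt{t\log t})$. If the noise is statistically
homogeneous and not constant in space, the number of peakons tends to
infinity and, for every $n$, the $n$-th tallest has height
$e^{\kappa t/2+o(t)}$ with an explicit $\kappa>0$. For such data and noises,
this proves the emergence of peakon trains conjectured by Crisan and Holm.
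\end{abstract}

\section{Introduction}

The Camassa-Holm (CH) equation \cite{CH} is an integrable model of shallow
water waves. In terms of the velocity $u$ and the momentum density $m$, it
reads
\begin{equation}
m_t+um_x+2u_xm=0,\qquad m=u-u_{xx},\qquad t>0,\ x\in\R. \label{CH}
\end{equation}
Its solitary waves are the peakons $pe^{-|x-pt|}$. If $m$ changes sign, the
wave may break \cite{McK}, whereas solutions with non-negative momentum are
global \cite{CM}. As $t\to\infty$, a decaying solution splits into a train of
peakons, one for each eigenvalue of the isospectral problem. J.~Eckhardt and
G.~Teschl \cite{ET} proved this by inverse spectral theory, following earlier
results for special solutions \cite{BSS,Li}.

The variational approach of D.~Holm \cite{Ho} leads to the following
stochastic version of (\ref{CH}), see \cite{HT,CrH}:
\begin{equation}
dm+(um_x+2u_xm)\,dt+\sum_k(\xi_km_x+2\xi_k'm)\circ dw_k(t)=0. \label{SCH}
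\end{equation}
Here the $\xi_k$ are given vector fields on $\R$, the $w_k$ are independent
Wiener processes, and $\circ$ denotes Stratonovich integration. D.~Crisan and
D.~Holm \cite{CrH} conjectured that the time-asymptotic solutions of
(\ref{SCH}) ``will consist of emergent wave trains of peakons moving along
stochastic space-time paths''. If the $\xi_k$ are constant, a random shift of
$x$ removes the noise and the deterministic theory applies. For non-constant
bounded $\xi_k$, neither the energy nor the spectrum is conserved, and
inverse spectral theory no longer solves the equation.

For one non-constant vector field, S.~Albeverio, Z.~Brze\'zniak and
A.~Daletskii \cite{ABD} constructed unique local strong solutions of
(\ref{SCH}). Later work on CH equations with transport noise of this and
related forms includes a general local theory \cite{ART} and global
dissipative weak solutions \cite{GHKP}. The conjecture is supported by the
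simulations in \cite{BCH,HSS}, but to our knowledge it has not been proved
for any non-constant bounded vector fields. The closest rigorous results on
solitons driven by a space-dependent noise, such as \cite{BD,HZ} for the
Korteweg-de Vries equation, concern a small noise, data near one soliton and
a finite time window.

We prove the emergence of peakon trains for every continuous, non-negative,
non-zero initial momentum of compact support, and every statistically
homogeneous, sufficiently smooth noise that is not constant in space. The
picture differs from the deterministic one. The noise amplifies the peakons,
and the heights of the tallest ones all grow at the exponential rate
$\kappa/2$, where $\kappa=\sum_k(\xi_k')^2$. This is the rate at which the
flow of the noise alone contracts short intervals, cf.\ \cite{LJ}. The rest
of the solution stays subexponential. If the noise decorrelates in space, a
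single peakon carries almost all the energy at most times.

The decomposition with a subexponential remainder holds for arbitrary bounded
smooth vector fields, including the single field of \cite{ABD}. In that last
case we do not know whether the peakons always outgrow the remainder. We do
not treat momenta that change sign, and we do not follow individual peakons
through collisions.

Our main tool is the Riccati form of the isospectral problem. Spectral
quantities have been used before to study randomly perturbed solitons
\cite{Ga,HZ}, and our use of a perturbation determinant and a diagonal Green
function is in the spirit of \cite{KV}. We combine them with an interaction
functional of Morawetz type, cf.\ \cite{PV,IT}; see \cite{Mo} for
monotonicity arguments for (\ref{CH}). The exact growth rate relies on a
variant of the mean projection identity for determinantal point processes
\cite{FSS,KL}. All the identities that we need are proved below.

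Section \ref{sec2} states the results and computes the action of the drift
and of the noise on the Riccati equation. In Section \ref{sec3} we bound the
number of large eigenvalues, prove the interaction estimate, extract the
peakons and find their growth rate. The main theorems are deduced in Section
\ref{main-proof}. Section \ref{sec4} contains the construction of the global
solution and the determinantal identities.

\section{Stochastic Camassa-Holm equation\label{sec2}}

\subsection{Formulation of the main results}

Let $w=(w_k)$ be a finite or infinite sequence of independent Wiener
processes on a filtered probability space, and let
$\xi=(\xi_k)\in C_b^4(\R,\ell^2)$. We write $|\cdot|$ and a dot for the norm
and the scalar product of $\ell^2$. Throughout the paper, $m_0$ is a
deterministic continuous function such that
\[
m_0\ge0,\qquad m_0\not\equiv0,\qquad m_0=0\text{ outside }J=[a_-,a_+].
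\]
The letter $C$ denotes deterministic constants that depend only on $\xi$ and
$m_0$ and may change from line to line.

\begin{definition}
\label{def}A solution of (\ref{SCH}) is given by a continuous adapted
$H^1(J)\times H^1(J)$-valued process $(X,\eta)$ such that $X(0,a)=a$,
$\partial_aX=e^{\eta}$ and
\begin{equation}
dX=u(t,X)\,dt+\xi(X)\circ dw,\qquad
d\eta=u_x(t,X)\,dt+\xi'(X)\circ dw. \label{Lag}
\end{equation}
Here $u=\frac12e^{-|\cdot|}*m$, where $m(t,X(t,a))=m_0(a)e^{-2\eta(t,a)}$
and $m(t,\cdot)=0$ outside $X(t,J)$.
\end{definition}

By Lemma \ref{exist} below, there is a unique solution, it is global, and it
satisfies (\ref{SCH}) in the sense of distributions. The definition is the
usual representation by stochastic characteristics \cite{Ku}, which is also
valid for the strong solutions of \cite{ABD}. Set
\[
\rho(t)=\exp\sqrt{(t+2)\log(t+2)}.
\]
Every power of $\rho$ is $e^{o(t)}$.

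\begin{theorem}
\label{main1}There are a constant $C$ and a random set
$\TT\subset[0,\infty)$ such that the following holds almost surely.

(i) We have $\int_\TT\rho(t)\,dt<\infty$. For each $t\notin\TT$ there are
$N(t)\le\rho(t)^C$ heights $p_1(t)\ge\dots\ge p_{N(t)}(t)>0$ and positions
$q_j(t)$, which are Borel functions of $t$ and $m(t)$, such that
\begin{equation}
\Big\|u(t)-\sum_{j=1}^{N(t)}p_j(t)e^{-|\cdot-q_j(t)|}\Big\|_{H^1}
\le\rho(t)^C \label{res}
\end{equation}
and, for $i\ne j$,
\begin{equation}
|q_i(t)-q_j(t)|\ge\log\rho(t),\qquad
p_j(t)e^{-|q_i(t)-q_j(t)|}\le\rho(t)^C. \label{sep}
\end{equation}

(ii) For all large $t$, including those in $\TT$, the function $u(t)$ is
uniformly within $1/\rho(t)$ of a sum of at most $\rho(t)^C$ positive
peakons, not necessarily separated.
\end{theorem}

The strength of Theorem \ref{main1} comes from comparing $\rho$ with the size
of the solution. We determine this size under the following condition.

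\begin{condition}
\label{hom}The functions $|\xi|$ and $|\xi'|$ are constant, and
$\kappa:=|\xi'|^2>0$.
\end{condition}

It holds whenever $\xi$ is not constant and the covariance
$\xi(x)\cdot\xi(y)$ depends only on $x-y$. Examples are
$\xi=(\cos x,\sin x)$ and a mollified white noise, that is,
$\xi(x)=f(x-\cdot)\in L^2\cong\ell^2$ with $0\ne f\in H^4$.

\begin{theorem}
\label{main2}Under Condition \ref{hom}, the following holds almost surely.

(i) We have $t^{-1}\log\|u(t)\|_{H^1}\to\kappa/2$ as $t\to\infty$. As
$t\to\infty$ outside $\TT$,
\[
N(t)\to\infty\qquad\text{and}\qquad
\frac1t\log p_n(t)\to\frac\kappa2\quad\text{for every }n\ge1.
\]
In particular, the relative error in (\ref{res}) is at most
$e^{-\kappa t/2+o(t)}$.

(ii) If, in addition, $\inf_{|x-y|\ge L}|\xi'(x)-\xi'(y)|>0$ for some $L$, as
is the case for a mollified white noise, then
\[
\big\|u(t)-p_1(t)e^{-|\cdot-q_1(t)|}\big\|_{H^1}=o\big(\|u(t)\|_{H^1}\big)
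\]
as $t\to\infty$ along a random set of density one.
\end{theorem}

The proof has three parts. We first show that the isospectral problem has at
most $\rho^C$ large eigenvalues at time $t$. This bounds an interaction
functional, whose rate of change is large unless the tall part of $u$
consists of separated peakons. Finally, separation allows us to compute the
It\^o drift of the symmetric functions of the eigenvalues.

\subsection{Reduction to a Riccati equation}

Let $\phi_\varepsilon$ be the flow of a vector field $v$. It acts on the
state by
$(X,\eta)\mapsto(\phi_\varepsilon(X),\eta+\log\phi_\varepsilon'(X))$. We
denote by $\delta_v$ the derivative along this action at $\varepsilon=0$. A
function $\Psi(m,x)$ is regarded as a function of the state by putting
$x=X(a)$, so that the point moves together with the momentum:
\[
\delta_v\Psi=\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}
\Psi(m_\varepsilon,\phi_\varepsilon(x)),\qquad
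m_\varepsilon(\phi_\varepsilon(x))\,\phi_\varepsilon'(x)^2=m(x).
\]
For instance, $\delta_vx=v$, $\delta_v\eta=v'$ and
$\delta_v(m\,dx)=-v'm\,dx$. Put
\[
\delta=(\delta_{\xi_k})_k,\qquad \LL=\frac12\sum_k\delta_{\xi_k}^2,\qquad
[\Psi]=|\delta\Psi|+|\LL\Psi|.
\]
All the functionals used below satisfy It\^o's formula (see Section
\ref{sec-lag}) in the form
\begin{equation}
d\Psi=(\delta_u\Psi+\LL\Psi)\,dt+\delta\Psi\cdot dw. \label{Ito}
\end{equation}

Let $m\ge0$ be bounded, measurable and compactly supported. Set
$M=\int m\,dx$ and
\[
A=u+u_x=\int_x^\infty e^{x-y}m(y)\,dy,\qquad
B=u-u_x=\int_{-\infty}^xe^{y-x}m(y)\,dy.
\]
Then $A,B\ge0$, $A+B\le M$, $A'=A-m$ and $B'=m-B$. For $\lambda>0$, let
$r=r_\lambda$ be the solution of
\begin{equation}
r'=\lambda m-r-r^2 \label{Ric}
\end{equation}
that vanishes to the left of the support of $m$. By comparison,
$0\le r\le\lambda B$, and $r$ increases with $\lambda m$. Define
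\[
\gamma=\frac1{1+r},\quad s=\frac r{1+r},\quad
G(x)=\int_{-\infty}^xr\,dy,\quad \Phi=G+\log(1+r),\quad
F_\lambda=\int_\R r\,dx.
\]
We write $F=F_1$ and $\Lambda=\lambda\partial_\lambda$. Equation (\ref{Ric})
gives
\begin{equation}
s'=\lambda m\gamma^2-s,\qquad \Phi'=\lambda m\gamma,\qquad
F_\lambda=\int\lambda m\gamma\,dx\le\lambda M. \label{sPhi}
\end{equation}
It follows that $\Phi(x)=F_\lambda(m\mathbf 1_{(-\infty,x]})$. Since
$\gamma$ decreases as $m$ increases, $F_\lambda$ is subadditive in $m$.

A bar marks the mirror image of a quantity under $x\mapsto-x$. Thus
$-\bar r'=\lambda m-\bar r-\bar r^2$, the function $\bar r$ vanishes to the
right of the support, and $\bar r\le\lambda A$. The reflection exchanges $A$
and $B$ and reverses the sign of $\delta_u$. The function
$g=(1+r+\bar r)^{-1}$ satisfies
\begin{equation}
g'=(r-\bar r)g,\qquad -g'+(1+2r)g=1. \label{g}
\end{equation}
Integrating $g'/g$, we see that $\int\bar r\,dx=F_\lambda$.

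To interpret $F_\lambda$, let $\mathcal H$ be the space $H^1(\R)$ with the
squared norm $\int(\psi'^2+\psi^2/4)\,dx$. Its reproducing kernel is
$k_x=e^{-|\cdot-x|/2}$. If $\nu$ is a finite signed measure or a bounded
density, let $K_\nu$ be the operator in $\mathcal H$ with the quadratic form
$\int\psi^2d\nu$. For a finite measure, its Hilbert-Schmidt norm is given by
\begin{equation}
\|K_\nu\|_{HS}^2=\iint e^{-|x-y|}\nu(dx)\nu(dy)
=2\big\|\tfrac12e^{-|\cdot|}*\nu\big\|_{H^1}^2. \label{HS}
\end{equation}
The eigenvalues $\mu_1\ge\mu_2\ge\dots\ge0$ of $K_m$ are those of the
isospectral problem $-\psi''+\psi/4=\mu^{-1}m\psi$, and their sum is $M$. Let
$e_n$ be their $n$-th elementary symmetric function, with $e_0=1$. We show in
Lemma \ref{det} that
\begin{equation}
e^{F_\lambda}=\prod_j(1+\lambda\mu_j)=\sum_{n\ge0}\lambda^ne_n. \label{Fdet}
\end{equation}
In particular, at most $F/\log2$ eigenvalues exceed $1$.

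\begin{lemma}
\label{var}(i) If $m$ is continuous, then
\begin{equation}
\delta_uG=-\tfrac12(B-r/\lambda),\qquad \delta_u\Phi=-\tfrac12As,\qquad
\delta_uF_\lambda=0. \label{flux}
\end{equation}

(ii) We have $\Lambda F_\lambda\le F_\lambda$. There is a constant $C_0$,
depending only on $\xi$, such that
\begin{gather}
[\log(1+r(x))]\le C_0,\qquad [G(x)]\le C_0F_\lambda,\qquad
[\Phi(x)]\le C_0F_\lambda, \label{n1}\\
[F_\lambda]\le C_0\min\{\Lambda F_\lambda,\ 1+\operatorname{diam}
\operatorname{supp}m\}. \label{n2}
\end{gather}
\end{lemma}

\pf Put
$\hat r(x)=\phi_\varepsilon'(x)\,r(m_\varepsilon,\phi_\varepsilon(x))$. Under
the flow, $G(x)$ becomes $\int_{-\infty}^x\hat r\,dy$, and $\log(1+r)$
becomes $\log(\phi_\varepsilon'+\hat r)-\log\phi_\varepsilon'$. Moreover,
\[
\hat r'=\lambda m-c\hat r-\hat r^2,\qquad
c=\phi_\varepsilon'-\phi_\varepsilon''/\phi_\varepsilon'.
\]
The first two $\varepsilon$-derivatives of $c$ at $0$ are $c_1=v'-v''$ and
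$c_2=(vc_1)'$. Let $Tf$ denote the solution of $z'+(1+2r)z=f$ that vanishes
near $-\infty$. The corresponding derivatives of $\hat r$ are
\[
\zeta_1=-T(c_1r),\qquad \zeta_2=-T(c_2r+2c_1\zeta_1+2\zeta_1^2).
\]

(i) For $v=u\in C_b^2$ we need only $\zeta_1$, and $c_1=m-B$. Substitution
shows that
\[
\zeta_1=\tfrac12\big(B-(r+r^2)/\lambda\big)=-\tfrac12(B-r/\lambda)'.
\]
This gives the first and third identities. Since
$\delta_ur=\zeta_1-\frac12(A-B)r$, we also have
$\delta_u\log(1+r)=\frac12(B-r/\lambda)-\frac12As$, which gives the second.

(ii) The operator $T$ preserves positivity, and $Tr\le\frac12$,
$T^2r\le\frac12$. Taking $v=\xi_k$ and using the Cauchy-Schwarz inequality in
$k$, we obtain
\[
\Big(\sum_k\zeta_{1,k}^2\Big)^{1/2}\le C\,Tr,\qquad
\sum_k|\zeta_{2,k}|\le C(Tr+T^2r).
\]
These quantities are bounded, so $[\log(1+r)]\le C$. By (\ref{g}),
$\int Tf\,dx=\int fg\,dx$. As $g\le1$, both $[G(x)]$ and $[F_\lambda]$ are at
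most $C\int rg\,dx$.

Next, $\Lambda r=T(\lambda m)$. Integration by parts and (\ref{g}) give
\[
\Lambda F_\lambda=\int\lambda mg\,dx=\int(r'+r+r^2)g\,dx
=\int rg(1+\bar r)\,dx\ge\int rg\,dx.
\]
Also $\Lambda F_\lambda\le F_\lambda$, because $g\le\gamma$. Finally,
$rg\le s\le1$, and $s'=-s$ outside the support. Hence
$\int rg\,dx\le1+\operatorname{diam}\operatorname{supp}m$. This proves
(\ref{n2}) and the bound for $G$. The bound for $\Phi(x)$ is (\ref{n2})
applied to $m\mathbf 1_{(-\infty,x]}$. \epf

\section{Peakon trains via monotonicity formulae\label{sec3}}

Condition \ref{hom} is not needed until Section \ref{sec-growth}.

\subsection{The number of large eigenvalues}

The first bound in (\ref{n2}) would allow $F$ to grow exponentially. The
second is of no direct use, because the support may be exponentially long. We
shall cut the momentum at a label near $a_+$ and use one bound on each side.
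The point is that such a label does not travel far, although fast peakons
pass through it.

Put $M_0=\int m_0\,da$, and let $a_0$ be the smallest label with
$\int_{a_-}^{a_0}m_0\,da=M_0/2$. Set $\ell_0(t)=X(t,a_0)-X(t,a_-)$ and
$\ell(t)=X(t,a_+)-X(t,a_-)$.

\begin{proposition}
\label{count}We have $\E(F(t)+\ell_0(t))\le\rho(t)^C$ for all $t\ge0$. Almost
surely, $F(t)\le\rho(t)^C$ for all large $t$.
\end{proposition}

\pf Let $\NN(t)=\sup_{\tau\le t}\E(1+F(\tau))$. The stochastic integrals in
steps 1--3 are martingales, by Lemma \ref{var} and the moment bounds
(\ref{mom}) below.

1) Fix $t$. We claim that there is a deterministic label $a\ge a_0$ such that
\begin{equation}
\int_a^{a_+}m_0\,db\le M_0e^{-C_0t},\qquad
\E\int_0^tu(\tau,X(\tau,a))\,d\tau\le C(1+t)^2\NN(t). \label{label}
\end{equation}
Take $\lambda=1$ and evaluate all functions along an arbitrary
characteristic. Put $\mathcal D=(B-r)+As$, so that $0\le\mathcal D\le M$. By
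(\ref{flux}), $\delta_u(G+\Phi)=-\mathcal D/2$. Since $0\le G+\Phi\le2F$,
formulae (\ref{Ito}) and (\ref{n1}) give
\begin{equation}
\E\int_0^t\mathcal D\,d\tau\le C(1+t)\NN(t). \label{D}
\end{equation}
Let $\sigma=1-2s\in[-1,1]$. We have $[\sigma]\le C$ and
$\delta_u\sigma=-\gamma(B-r-As)$, so $|\delta_u\sigma|\le\mathcal D$.
Moreover, since $\gamma B=\gamma(B-r)+s$,
\[
\sigma u_x=u-As-\gamma B\ge u-\mathcal D-1.
\]
Apply (\ref{Ito}) to $\sigma\eta$. As $\eta(0)=0$, $\delta_u\eta=u_x$ and
$[\eta]\le C$, we get
\[
\E\int_0^tu\,d\tau\le\E|\eta(t)|
+C\,\E\int_0^t(1+|\eta|)(1+\mathcal D)\,d\tau.
\]
For any $H\ge0$ we have $|\eta|\le H+e^{|\eta|-H}$. By (\ref{D}), the
right-hand side is therefore at most
\begin{equation}
C(1+H)(1+t)\NN(t)+Ce^{-H}\,\E\Big(e^{|\eta(t)|}
+\int_0^t(1+M)e^{|\eta|}d\tau\Big). \label{H}
\end{equation}
Choose $a_*\ge a_0$ with $\int_{a_*}^{a_+}m_0\,da=\frac12M_0e^{-C_0t}$, and
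average (\ref{H}) over $[a_*,a_+]$ with the weight $m_0$. Since
\[
\int_Jm_0e^{|\eta|}da\le M+\|m_0\|_\infty\,\ell,
\]
the bounds (\ref{mom}) show that the average of the second term is at most
$Ce^{Ct-H}$. Taking $H=Ct$, we obtain (\ref{label}) for some
$a\in[a_*,a_+]$.

2) Because $u\ge0$, equation (\ref{Lag}) and (\ref{label}) imply
\begin{equation}
\E\big(X(\tau,a)-X(\tau,a_-)\big)\le C(1+t)^2\NN(t),\qquad\tau\le t.
\label{length}
\end{equation}
Let $m^L(\tau)$ and $m^R(\tau)$ be the parts of $m(\tau)$ to the left and to
the right of $X(\tau,a)$. By (\ref{flux}) and its mirror image, for every
$\lambda>0$,
\[
\delta_uF_\lambda(m^L)\le0,\qquad
\delta_uF_\lambda(m^R)=\tfrac12B\bar s\le u\quad\text{at }X(\tau,a).
\]
The second bound in (\ref{n2}) and (\ref{length}) now give
\[
\E F_\lambda(m^L(t))\le\lambda M_0+C(1+t)^3\NN(t).
\]
For the right part, use the parameter
$\lambda(\tau)=\lambda e^{C_0(t-\tau)}$. Its time dependence adds
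$-C_0\Lambda F_{\lambda(\tau)}$ to the drift, which absorbs
$\LL F_{\lambda(\tau)}$ by the first bound in (\ref{n2}). Hence
\[
\E F_\lambda(m^R(t))\le\lambda e^{C_0t}\int_a^{a_+}m_0\,db
+\E\int_0^tu\,d\tau\le\lambda M_0+C(1+t)^2\NN(t).
\]
By subadditivity,
\begin{equation}
\E F_\lambda(t)\le2\lambda M_0+C(1+t)^3\NN(t), \label{key}
\end{equation}
where $C$ does not depend on $\lambda$.

3) The same change of parameter, applied to the whole of $m$, gives
$\E F_1(t+h)\le\E F_{\exp(C_0h)}(t)$ for $h\ge0$. Thus (\ref{key}) yields
\[
\NN(t+h)\le Ce^{C_0h}+C(1+t)^3\NN(t).
\]
Iterating this inequality from time $0$, we find
\[
\NN(t)\le Ce^{C_0h}\big(C(1+t)^3\big)^{1+t/h}.
\]
The choice $h=\log\rho(t)$ gives $\NN\le\rho^C$. Since $a\ge a_0$, the bound
for $\E\ell_0$ follows from (\ref{length}).

4) As $1/\rho$ is integrable, we have $\int_0^\infty F\rho^{-C}dt<\infty$
almost surely for some $C$. The drift of $F\rho^{-C}$ is at most
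$C_0F\rho^{-C}$. By Lemma \ref{RS} below, this process is almost surely
bounded. Increasing $C$ by one completes the proof. \epf

\subsection{An interaction estimate}

From now on, $r,s,\gamma$ and their mirror images refer to $\lambda=1$ unless
another value is indicated. Define
\begin{equation}
Q=\int\Big(s^2(A-\bar s)+\bar s^2(B-s)
+\frac{s\bar s}{1-s\bar s}\,(As+B\bar s)\Big)dx. \label{Q}
\end{equation}
Each term is non-negative, because $s\le r\le B$ and $\bar s\le\bar r\le A$.

\begin{proposition}
\label{Mor}For some $C$, we have $\int_0^\infty Q\rho^{-C}dt<\infty$ almost
surely.
\end{proposition}

\pf We use the parameters $\lambda=1,2$ and the functional
\[
I=\int\Phi_2\,d\Phi_1=\int\Phi_2\gamma_1m\,dx,\qquad
0\le I\le F_2F_1\le2F^2.
\]
The function $\delta_u\Phi_1=-As_1/2$ vanishes at both ends of $X(J)$.
Therefore (\ref{flux}), (\ref{sPhi}) and integration by parts give
\[
\delta_uI=\int(\delta_u\Phi_2)\,d\Phi_1-\int(\delta_u\Phi_1)\,d\Phi_2
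=\frac12\int Am\Delta\,dx,
\]
where $\Delta=\gamma_1\gamma_2(2r_1-r_2)$. From (\ref{Ric}) and
$(\log\gamma_\lambda)'=r_\lambda-\lambda m\gamma_\lambda$, we obtain
\[
\Delta'+(1+m\gamma_1+2m\gamma_2)\Delta=s_1s_2.
\]
Hence $\Delta\ge0$. Also $s_2\ge s_1=s$ and $\gamma_2\le\gamma_1=\gamma$.
Thus every $C^1$ function $f\ge0$ that vanishes to the right of the support
satisfies
\begin{equation}
\int s^2f\,dx\le\int\Delta\,(-f'+f+3m\gamma f)\,dx. \label{dual}
\end{equation}

We make two choices of $f$. For $f=A-\bar s$, we have $\gamma f\le A$ and
\[
-f'+f=m(1-\bar\gamma^2)\le2m\bar s\le2mA.
\]
For the second choice, let
$\omega=\bar s/(1-s\bar s)=\bar r/(1+\gamma\bar r)$. Differentiation gives
$-\omega'+\omega=m(1-2\gamma\omega)\le m$. Moreover, $\omega\le A$ and
$\gamma\omega\le1$. So $f=A\omega$ also satisfies $\gamma f\le A$ and
\[
-f'+f=A(-\omega'+\omega)+(m-A)\omega\le2mA.
\]
In both cases the right-hand side of (\ref{dual}) is at most $10\,\delta_uI$.
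Adding these two inequalities and their mirror images, we find that
\[
Z=2F^2-I+\bar I\ge0\qquad\text{satisfies}\qquad\delta_uZ\le-Q/20.
\]

In terms of labels, $I=\int_J\Phi_2\,e^{-\eta-\log(1+r_1)}m_0\,da$. Lemma
\ref{var}(ii) and the product rule give $|\LL I|\le CF^2$. The same bound
holds for $\bar I$ and $F^2$, and thus for $Z$. By Proposition \ref{count},
there is a constant $C'$ such that $F^2\rho^{-C'}$ is almost surely
integrable. The drift of $Z\rho^{-C'}$ is at most $(CF^2-Q/20)\rho^{-C'}$,
and the claim follows from Lemma \ref{RS}. \epf

\subsection{Decomposition into peakons}

The next lemma is deterministic and concerns a fixed time. In it, $C$ is an
absolute constant and $C_L$ depends only on $L$. We use the notation
\[
D_L=\iint_{0<y-x\le L}(y-x)\,m(x)m(y)\,dx\,dy.
\]

\begin{lemma}
\label{struct}There is an absolute constant $R_0$ with the following
property. Let $m\ge0$ be continuous and compactly supported, and let
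$F,Q\le R$ with $R\ge R_0$. Then there are $N\le CR$ points $q_j$ and numbers
$p_j\in[R^2,M]$, which are Borel functions of $(m,R)$, such that
\begin{equation}
p_je^{-|q_i-q_j|}\le CR\quad(i\ne j),\qquad
\Big\|u-\sum_jp_je^{-|\cdot-q_j|}\Big\|_{H^1}\le CR^3. \label{st1}
\end{equation}
If $L\ge1$ and $R\ge128e^{4L}$, then also
\begin{equation}
D_L\le C_LR^6\sqrt{1+M}. \label{st2}
\end{equation}
\end{lemma}

\pf We shall repeatedly use that $e^xs$ and $e^xB$ are non-decreasing, while
$e^{-x}\bar s$ and $e^{-x}A$ are non-increasing.

1) Consider the compact set $\mathcal C=\{x:r(x)=\bar r(x)\ge R^2\}$. Put
$q_1=\min\mathcal C$ and $q_{j+1}=\min(\mathcal C\cap[q_j+1,\infty))$, as
long as these sets are non-empty. Let $p_j=r(q_j)=\bar r(q_j)$.

On $[q_i,q_i+1]$ we have $r\ge s\ge1/(2e)$, so $N\le2eF$. If $j>i$, then
$A\ge p_je^{-(q_j-q_i)}$ on the same interval. The first term of (\ref{Q})
gives
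\[
Q\ge(2e)^{-2}\big(p_je^{-(q_j-q_i)}-1\big).
\]
Together with its mirror image, this proves the first bound in (\ref{st1}).
In particular, $|q_i-q_j|\ge\log(R/C)\ge5$ if $R_0$ is large.

The open set $\{r+\bar r>2R^2\}$ has measure at most $1/R\le1$. Each of its
components contains a maximum point of $r+\bar r$, and this point belongs to
$\mathcal C$ by (\ref{g}). Consequently,
\begin{equation}
r(x)+\bar r(x)\le2R^2\qquad\text{if }|x-q_j|\ge2\text{ for all }j.
\label{away}
\end{equation}

2) We show that $\bar r$ drops quickly to the right of each point $q=q_j$.
Write $p=p_j$. Let $L\ge1$ and $R\ge128e^{2L}$, and put $\Gamma=2e^{2L}R$, so
that $p\ge64\Gamma$. Fix $0<d\le L$ and set $z=\bar r(q+d)$. On $[q,q+d]$,
\[
s\bar s\ge\frac p{1+p}\,\frac z{1+z}\,e^{-d},\qquad
B\bar s\ge\frac{pz}{1+z}\,e^{-d},\qquad
1-s\bar s\le d+\frac1p+\frac1{1+z}.
\]
The last term of (\ref{Q}) therefore gives
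\begin{equation}
pd\,\frac{z^2}{(1+z)^2}\le\Gamma\Big(d+\frac1p+\frac1{1+z}\Big). \label{z}
\end{equation}
If $z\le1$, it follows that $z^2\le C_LR/(pd)$. If $z\ge1$ and
$d\ge16\Gamma/p^2$, then $\Gamma d$ and $\Gamma/p$ are both at most $pd/16$.
In this case (\ref{z}) gives $z\le8\Gamma/(pd)\le p$. Finally, suppose that
$d\le16\Gamma/p^2$, so that $d\le1/(4p)$. The inequality
$\bar s(q)\ge e^{-d}\bar s(q+d)$ implies $(1+p)^{-1}\le d+(1+z)^{-1}$. Hence
$z\le4p\le64\Gamma/(pd)$. In all cases,
\[
\bar r(q+d)\le C_L\min\Big\{p,\frac R{pd}\Big\}
+C_L\min\Big\{1,\sqrt{\frac R{pd}}\Big\}.
\]
The first minimum is at most $p^{1/4}(R/(pd))^{3/4}$. We conclude that
\begin{equation}
\int_q^{q+L}\bar r^2dx\le C_LR,\qquad
\int_q^{q+L}\bar r\,dx\le\frac{C_LR}{\sqrt p},\qquad
d\,\bar r(q+d)\le C_L. \label{near}
\end{equation}
The same bounds hold for $r$ to the left of $q$.

3) Choose $\chi:\R\to[0,1]$ equal to $1$ on each $[q_j-2,q_j)$ and to $0$ on
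each $[q_j,q_j+2]$, with no other jumps, and with $|\chi'|\le1$ away from the
$q_j$. The function $h=\chi r-(1-\chi)\bar r$ jumps by $-2p_j$ at $q_j$. Put
$m^\sharp=2\sum_jp_j\delta(\cdot-q_j)$, a sum of Dirac masses. The two
Riccati equations give, in the sense of distributions,
\begin{equation}
m-m^\sharp=h'+h_0,\qquad
h_0=\chi(r+r^2)+(1-\chi)(\bar r+\bar r^2)-\chi'(r+\bar r), \label{Miura}
\end{equation}
where $\chi'$ is the pointwise derivative. By (\ref{near}) with $L=2$ and by
(\ref{away}),
\[
\int\big(\chi r^2+(1-\chi)\bar r^2\big)dx\le CNR+4R^2F\le CR^3.
\]
Hence $\|h\|_{L^2}^2+\|h_0\|_{L^1}\le CR^3$, and so
$\|m-m^\sharp\|_{H^{-1}}\le CR^3$. This is the second bound in (\ref{st1}).

4) Now let $R\ge128e^{4L}$ and use (\ref{near}) with $2L$ in place of $L$.
Since $m=-\bar r'+\bar r+\bar r^2$, integration by parts gives
\[
\int_q^{q+2L}(x-q)m\,dx\le\int_q^{q+2L}\bar r\,\big(1+(x-q)(1+\bar r)\big)dx
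\le\frac{C_LR}{\sqrt p}.
\]
The same estimate holds to the left of $q$. Let
$\psi(x)=\max\{0,\min(|x|,2L-|x|)\}$ and
$\mathcal B(\nu,\nu')=\iint\psi(x-y)\,\nu(dx)\nu'(dy)$. As
$|\hat\psi(k)|\le C_L/(1+k^2)$, the form $\mathcal B$ is bounded on $H^{-1}$.
Also $\mathcal B(m^\sharp,m^\sharp)\ge0$. Therefore
\[
D_L\le\mathcal B(m,m)\le\mathcal B(m-m^\sharp,m-m^\sharp)
+2\mathcal B(m^\sharp,m)\le C_LR^6+C_LR\sum_j\sqrt{p_j}.
\]
Since $p_j\le M$ and $N\le CR$, this proves (\ref{st2}). \epf

We can now define the exceptional set. By Propositions \ref{count} and
\ref{Mor}, for a sufficiently large $C_1$ the function $R(t)=\rho(t)^{C_1}$
satisfies $R\ge R_0$ and, almost surely,
$\int_0^\infty(F+Q+\ell_0)\rho R^{-1}dt<\infty$. Set
\begin{equation}
\TT=\{t\ge0:F(t)+Q(t)+\ell_0(t)>R(t)\}. \label{T}
\end{equation}
Then $\int_\TT\rho\,dt<\infty$ almost surely, and Lemma \ref{struct} applies
at every $t\notin\TT$.

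\subsection{Growth of the eigenvalues\label{sec-growth}}

Assume Condition \ref{hom}, and put $\varphi(d)=(d/2)^2/\sinh^2(d/2)$. This
function decreases from $1$ to $0$ on $(0,\infty)$. In Lemma \ref{gen} below
we prove that $|\delta\log e_n|\le2n\sqrt\kappa$ and
\begin{gather}
\LL F_\lambda\le\frac\kappa2\Lambda F_\lambda+C\Lambda^2F_\lambda,
\label{g1}\\
\LL\log M=\frac\kappa2+\mathcal V,\qquad
\mathcal V=\frac1{4M^2}\iint|\xi'(x)-\xi'(y)|^2m(x)m(y)\,dx\,dy,
\label{g2}\\
\LL\log e_n\ge\frac\kappa2\max\Big\{1,\ n-(n-1)\varphi(L)
-\frac{D_Le_{n-2}}{e_n}\Big\},\qquad n\ge2,\ L>0. \label{g3}
\end{gather}
By (\ref{flux}) and (\ref{Fdet}), $\delta_ue_n=0$. The martingale part of
$\log e_n$ has a bounded integrand, so it is $o(t)$. Thus, almost surely,
\begin{equation}
\log e_n(t)=\int_0^t\LL\log e_n\,d\tau+o(t). \label{LLN}
\end{equation}

\begin{proposition}
\label{growth}Almost surely, $t^{-1}\log M(t)\to\kappa/2$, and
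$t^{-1}\log\mu_n(t)\to\kappa/2$ for every $n$.
\end{proposition}

\pf Put $\Sigma_n=\sum_{j\ge n}\mu_j$, so that $\Sigma_1=e_1=M$. We have
\begin{equation}
\mu_n\le\Sigma_n\le(1+\mu_n)F,\qquad
e_n\le e_{n-1}\Sigma_n\le ne_n. \label{elem}
\end{equation}
The first chain follows from (\ref{Fdet}) and $\log(1+x)\ge x/(1+x)$. For the
second, note that the largest of $n$ distinct indices is at least $n$, and
that the sum of the $\mu_j$ outside any set of $n-1$ indices is at least
$\Sigma_n$.

1) We begin with the upper bound. For $0<\theta<1$, let
$Z_\theta=\int_0^1F_\lambda\lambda^{-1-\theta}d\lambda$. Integration by parts
gives
\[
\int_0^1\Lambda F_\lambda\frac{d\lambda}{\lambda^{1+\theta}}
=F+\theta Z_\theta,\qquad
\int_0^1\Lambda^2F_\lambda\frac{d\lambda}{\lambda^{1+\theta}}
\le2F+\theta^2Z_\theta.
\]
By (\ref{g1}), the drift of $Z_\theta$ is at most $\beta Z_\theta+CF$, where
$\beta=\kappa\theta/2+C\theta^2$. Proposition \ref{count} and Lemma \ref{RS}
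show that $e^{-\beta t}Z_\theta$ is almost surely bounded. If $\mu_1\ge1$,
then $F_\lambda\ge\log(1+\lambda\mu_1)$ gives $Z_\theta\ge\mu_1^\theta/2$.
Hence $\limsup t^{-1}\log\mu_1\le\kappa/2+C\theta$. Letting $\theta\to0$
along a sequence and using (\ref{elem}), we obtain
\begin{equation}
M\le e^{\kappa t/2+o(t)},\qquad e_n\le M^n\le e^{n\kappa t/2+o(t)}.
\label{upper}
\end{equation}

2) Next we show that $\Sigma_n\ge e^{-o(t)}$ outside $\TT$. The integral of
$\sqrt m$ over $X(t,[a_-,a_0])$ is a positive constant $c$, by Definition
\ref{def}. Write
$\sqrt{\lambda m}=\sqrt{\lambda m\gamma_\lambda}\sqrt{1+r_\lambda}$. The
Cauchy-Schwarz inequality and (\ref{Fdet}) give
\[
c\sqrt\lambda\le\sqrt{F_\lambda(\ell_0+F_\lambda)}\le\ell_0+F_\lambda
\le\ell_0+(n-1)\log(1+\lambda M)+\lambda\Sigma_n.
\]
Take $\lambda=e^{\varepsilon t}$ with $\varepsilon>0$. Outside $\TT$ we have
$\ell_0\le R$, and the logarithm is $O(t)$. So
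$\Sigma_n\ge e^{-\varepsilon t}$ for all large $t\notin\TT$.

3) We prove by induction that $t^{-1}\log e_n\to n\kappa/2$. This is trivial
for $n=0$. For $n=1$ it follows from (\ref{g2}), (\ref{LLN}) and
(\ref{upper}). Let $n\ge2$ and fix $L\ge1$. By the induction hypothesis,
(\ref{elem}), step 2 and (\ref{st2}), we have
\[
\frac{e_n}{e_{n-2}}\ge\frac{\Sigma_ne_{n-1}}{ne_{n-2}}\ge
e^{\kappa t/2-o(t)},\qquad D_L\le e^{\kappa t/4+o(t)},\qquad t\notin\TT.
\]
So the last term in (\ref{g3}) tends to zero outside $\TT$. On $\TT$, which
has finite measure, $\LL\log e_n$ is non-negative. Thus (\ref{LLN}) gives
\[
\liminf_{t\to\infty}t^{-1}\log e_n\ge\frac\kappa2\big(n-(n-1)\varphi(L)\big).
\]
Let $L\to\infty$ and use (\ref{upper}) to complete the induction.

By (\ref{elem}), it follows that $\Sigma_n=e^{\kappa t/2+o(t)}$. Since
$F\le e^{o(t)}$, the same holds for $\mu_n$. \epf

\subsection{Proof of the main results\label{main-proof}}

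\noindent\textbf{Proof of Theorem \ref{main1}.} (i) Take $\TT$ from
(\ref{T}), apply Lemma \ref{struct} with $R=R(t)$, and renumber the peakons
by decreasing height. If $C_1$ is large, then
$|q_i-q_j|\ge\log(R/C)\ge\log\rho$. The remaining assertions are contained in
the lemma.

(ii) Let $\lambda=5\rho(t)$ and $r=r_\lambda$. Choose points $x_j$ with
$G_\lambda(x_j)=j$ for the integers $1\le j<F_\lambda$. Since
$F_\lambda\le\lambda F$, there are at most $\rho^C$ of them for large $t$.
Let $v$ be the linear combination of the functions $e^{-|\cdot-x_j|}$ that
agrees with $u$ at these points.

On each complementary interval $U$, we have $\int_Ur\,dy\le1$ and
\[
\lambda(u-v)(x)=\int_U\mathcal G(x,y)\,\lambda m\,dy
=\int_U\mathcal G(x,y)(r'+r+r^2)\,dy,
\]
where $\mathcal G$ is the Dirichlet Green function of $1-\partial_x^2$ on
$U$. With $d=\sup U-y\le\infty$, it satisfies $|\partial_y\mathcal G|\le1$
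and $0\le\mathcal G\le\min(1,d)$. Comparison of (\ref{Ric}) with the equation
without its source term gives
\[
1\ge\int_y^{y+d}r\,dx\ge\log\big(1+r(y)(1-e^{-d})\big).
\]
Hence $r\mathcal G\le e$. Integrating the term with $r'$ by parts, we obtain
$0\le\lambda(u-v)\le2+e<5$. Finally, $u$ is $C^1$ and $u-v$ has a minimum at
each $x_j$, so the coefficients of $v$ are non-negative. \epf

\noindent\textbf{Proof of Theorem \ref{main2}.} (i) By (\ref{HS}),
$\mu_1^2\le2\|u\|_{H^1}^2\le M^2$, so the first limit follows from
Proposition \ref{growth}.

For $t\notin\TT$, let $u^\sharp$ be the train in (\ref{res}) and $m^\sharp$
its momentum. Put $p_n=0$ for $n>N$. The non-zero eigenvalues of
$K_{m^\sharp}$ are those of the matrix
$\big(2\sqrt{p_ip_j}\,e^{-|q_i-q_j|/2}\big)$. By (\ref{sep}), the
off-diagonal row sums of $\big(e^{-|q_i-q_j|/2}\big)$ tend to zero uniformly.
The min-max principle shows that the $n$-th eigenvalue of $K_{m^\sharp}$ is
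$(2+o(1))p_n$. Using the same principle with (\ref{HS}) and (\ref{res}), we
get
\begin{equation}
\mu_n=(2+o(1))p_n+O(\rho^C),\qquad t\notin\TT. \label{mup}
\end{equation}
Proposition \ref{growth} now gives $p_n=e^{\kappa t/2+o(t)}$ for every $n$.
In particular, $N\to\infty$.

(ii) By (\ref{g2}), (\ref{LLN}) and Proposition \ref{growth},
$t^{-1}\int_0^t\mathcal V\,d\tau\to0$. As $\mathcal V\ge0$, there is a set of
density one, disjoint from $\TT$, along which $\mathcal V\to0$. We may assume
that $L\ge1$. Along this set, formula (\ref{en}) below, the hypothesis on
$\xi'$ and (\ref{st2}) give
\[
e_2\le D_L+\iint_{y-x>L}m(x)m(y)\,dx\,dy\le D_L+CM^2\mathcal V=o(M^2).
\]
Since $2\|u\|_{H^1}^2=\sum_j\mu_j^2=M^2-2e_2\le\mu_1M$, we have $\mu_1\sim M$.
By (\ref{mup}) and (\ref{res}), it follows that
$\|u^\sharp\|_{H^1}^2\sim\|u\|_{H^1}^2\sim2p_1^2$. Positive peakons have
positive scalar products in $H^1$, so
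\[
\big\|u^\sharp-p_1e^{-|\cdot-q_1|}\big\|_{H^1}^2
\le\|u^\sharp\|_{H^1}^2-2p_1^2=o(p_1^2).
\]
Together with (\ref{res}), this proves the claim. \epf

\begin{remark}
A single peakon solves (\ref{SCH}) when
\begin{equation}
dq=p\,dt+\xi(q)\circ dw,\qquad dp=-p\,\xi'(q)\circ dw. \label{one}
\end{equation}
The train follows this law in a weak sense. For $f\in C_b^3$, compare the
process $\frac12\int fm\,dx$ with $\sum_jp_jf(q_j)$, where the drift and the
diffusion coefficient of the latter are computed from (\ref{one}). At times
$t\notin\TT$, the drifts differ by $O(\rho^C(1+p_1)^{3/2})$ and the diffusion
coefficients by $O(\rho^C)$, while their natural sizes are $p_1^2$ and $p_1$.

Indeed, the terms of (\ref{weak}) that are linear in $m$ are compared by
(\ref{Miura}), since $\|h\|_{L^1}+\|h_0\|_{L^1}\le CR^3$. The quadratic term
equals $\int\big(\frac12f'(3u^2+u_x^2)+f''uu_x\big)dx$. This form is bounded
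on $H^1$ and takes the value $2p^2f'(q)$ on a peakon. Its cross terms are
$O(p_ip_je^{-|q_i-q_j|/2})$, and these are bounded by (\ref{sep}).
\end{remark}

\begin{remark}
Exact homogeneity is not needed for the train to dominate the remainder.
Suppose only that $-\xi\cdot\xi''\ge\kappa_0>0$, a property which is stable
under small perturbations in $C_b^2$. Then (\ref{Llog}) below gives
$\LL\log M\ge\kappa_0/2$. By (\ref{LLN}) and (\ref{elem}), which do not use
homogeneity, $\|u(t)\|_{H^1}\ge e^{\kappa_0t/2-o(t)}$ almost surely.
\end{remark}

\section{Auxiliary results\label{sec4}}

\subsection{The Lagrangian system\label{sec-lag}}

\begin{lemma}
\label{exist}There is a unique solution in the sense of Definition \ref{def},
and it exists for all $t\ge0$. It satisfies (\ref{SCH}) in the sense of
distributions, and
\begin{equation}
\E\big(M(t)^2+\ell(t)^2+\eta(t,a)^2\big)\le Ce^{Ct},\qquad a\in J.
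\label{mom}
\end{equation}
\end{lemma}

\pf For arbitrary $(X,\eta)\in H^1(J)^2$, put
\[
\mathsf A(a)=\int_a^{a_+}e^{X(a)-X(b)-\eta(b)}m_0(b)\,db,\qquad
\mathsf B(a)=\int_{a_-}^ae^{X(b)-X(a)-\eta(b)}m_0(b)\,db.
\]
Consider (\ref{Lag}) with $u(X)$ and $u_x(X)$ replaced by
$(\mathsf A+\mathsf B)/2$ and $(\mathsf A-\mathsf B)/2$. Since $H^1(J)$ is a
Banach algebra and $\xi\in C_b^4$, the It\^o coefficients of this system are
Lipschitz on bounded sets, the diffusion coefficient in the Hilbert-Schmidt
norm. Hence there is a unique maximal solution, which can end only by
explosion of the norm, see \cite{DZ}.

We have
$\partial_a(\mathsf A+\mathsf B)=(\mathsf A-\mathsf B)\,\partial_aX$. So
$\partial_aX$ and $e^\eta$ solve the same linear equation with the same
initial value, and they coincide. Under this constraint, $\mathsf A=A(X)$ and
$\mathsf B=B(X)$. The system is therefore equivalent to (\ref{Lag}).

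Applying It\^o's formula to $\int fm\,dx=\int_Jf(X)e^{-\eta}m_0\,da$, we get
\begin{equation}
d\int fm\,dx=\int(uf'-u_xf)m\,dx\,dt+\int(\xi f'-\xi'f)m\,dx\circ dw.
\label{weak}
\end{equation}
This is the weak form of (\ref{SCH}). Take $f=1$. As $\int u_xm\,dx=0$, the
process $\log M$ has bounded It\^o coefficients. Thus $M$ cannot explode.

Until $M$ reaches a level $n$, we have $|u|+|u_x|\le n$. Up to that time the
coefficients of $X(\cdot,a)$ and $\eta(\cdot,a)$ are bounded uniformly in
$a$, and the It\^o coefficients of
\[
d\,\partial_a\eta=\big(u(X)e^\eta-m_0e^{-\eta}\big)dt+\xi''(X)e^\eta\circ dw
\]
are bounded by $C_ne^{|\eta|}$. By Doob's inequality, the supremum of the
stopped $H^1$ norm over any finite time interval has a finite second moment.
The solution is therefore global.

The bound for $M$ in (\ref{mom}) follows from the equation for $\log M$. The
other two follow from it, (\ref{Lag}) and $|u|+|u_x|\le M$. \epf

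We next justify (\ref{Ito}). As a function of the label, $r(X(a))$ solves
\[
\partial_ar=\lambda m_0e^{-\eta}-e^\eta(r+r^2),\qquad r|_{a=a_-}=0,
\]
and stays in $[0,\lambda M]$. It is therefore a smooth function of
$\lambda\ge0$ and $\eta\in C(J)$, with all derivatives bounded on bounded
sets. The other functionals of Section \ref{sec3} to which (\ref{Ito}) is
applied are obtained from such solutions by smooth operations and
integration. For $\log e_n$, note that (\ref{en}) bounds $e_n$ from below on
bounded sets. So It\^o's formula in the Hilbert space $H^1(J)^2$ applies
\cite{DZ}. The Stratonovich vector fields of (\ref{Lag}) are $\delta_u$ and
$\delta_{\xi_k}$, which gives (\ref{Ito}).

The following fact is a well-known continuous-time form of the
Robbins-Siegmund lemma.

\begin{lemma}
\label{RS}Let $Z\ge0$ be a continuous It\^o process with a deterministic
initial value. Suppose that its drift is at most $\alpha-\beta$, where
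$\alpha,\beta\ge0$ are progressively measurable and
$\int_0^\infty\alpha\,dt<\infty$ almost surely. Then $\sup_tZ(t)<\infty$ and
$\int_0^\infty\beta\,dt<\infty$ almost surely.
\end{lemma}

\pf Let $Y$ be the local martingale part of $Z$, and stop when
$\int_0^t\alpha\,d\tau$ reaches $n$. Up to that time,
$0\le Z+\int_0^t\beta\,d\tau\le Z(0)+n+Y$. The stopped right-hand side is a
non-negative local martingale, so its paths are bounded. Almost surely, the
stopping time is infinite for some $n$. \epf

\subsection{Determinantal identities}

For a configuration $x_1<\dots<x_n$, put $d_i=x_{i+1}-x_i$ and
\[
W_n=\prod_{i=1}^{n-1}(1-e^{-d_i})\prod_{i=1}^nm(x_i)\,dx_i,\qquad W_0=1.
\]

\begin{lemma}
\label{det}Formula (\ref{Fdet}) holds, and
\begin{equation}
e_n=\int_{x_1<\dots<x_n}W_n. \label{en}
\end{equation}
\end{lemma}

\pf For a bounded operator $\mathsf S$ in $\mathcal H$, the Fredholm
expansion (see \cite{Si}) reads
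\begin{equation}
\det(1+\lambda K_m\mathsf S)=\sum_{n\ge0}\lambda^n\int_{x_1<\dots<x_n}
\det\big((k_{x_i},\mathsf Sk_{x_j})_{\mathcal H}\big)\prod_im(x_i)\,dx_i.
\label{Fred}
\end{equation}
Row reduction gives
$\det\big(e^{-|x_i-x_j|/2}\big)=\prod_i(1-e^{-d_i})$. So $\mathsf S=1$ yields
(\ref{en}).

Let $Y=\gamma_\lambda e^{\Phi_\lambda}$. By (\ref{sPhi}),
$(e^{\Phi_\lambda})'=\lambda mY$ and
$(s_\lambda e^{\Phi_\lambda})'=\lambda mY-s_\lambda e^{\Phi_\lambda}$. Hence
\[
Y(x)=1+\lambda\int_{-\infty}^x(1-e^{y-x})m(y)Y(y)\,dy,\qquad
e^{F_\lambda}=1+\lambda\int mY\,dx.
\]
Iterating the Volterra equation, we obtain
$e^{F_\lambda}=\sum_n\lambda^n\int W_n$. \epf

\begin{lemma}
\label{gen}Under Condition \ref{hom}, we have
$|\delta\log e_n|\le2n\sqrt\kappa$, and (\ref{g1})--(\ref{g3}) hold.
\end{lemma}

\pf 1) We regard $W_n$ as a density in the labels. Then
\[
S:=\delta\log W_n=-\sum_{i=1}^n\xi'(x_i)
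+\sum_{i=1}^{n-1}\frac{\xi(x_{i+1})-\xi(x_i)}{e^{d_i}-1}.
\]
Since $|\xi(x_{i+1})-\xi(x_i)|\le\sqrt\kappa\,d_i$, we have
$|S|\le2n\sqrt\kappa$. Condition \ref{hom} implies $\xi\cdot\xi'=0$ and
$\xi\cdot\xi''=-\kappa$. A second differentiation therefore gives
\begin{equation}
2\LL\log W_n=n\kappa-\sum_{i=1}^{n-1}
\frac{|\xi(x_{i+1})-\xi(x_i)|^2}{4\sinh^2(d_i/2)}
\ \in\ \Big[n\kappa-\kappa\sum_i\varphi(d_i),\ n\kappa\Big]. \label{LW}
\end{equation}
Let $\langle\cdot\rangle$ and $\Var$ denote the mean and the variance under
the probability measure $W_n/e_n$. Then $\delta\log e_n=\langle S\rangle$ and
\begin{equation}
\LL\log e_n=\langle\LL\log W_n\rangle+\frac12\sum_k\Var S_k. \label{Llog}
\end{equation}
This proves the bound for $\delta\log e_n$. For $n=1$ it gives (\ref{g2}).

2) Remove a consecutive pair $x_i,x_{i+1}$ from a configuration. The original
weight is at most $d_i\,m(x_i)m(x_{i+1})\,dx_i\,dx_{i+1}$ times the weight of
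the remaining points, because the factors $1-e^{-d}$ are increasing in $d$
and bounded by $\min(1,d)$. Consequently,
\[
\big\langle\#\{i:d_i\le L\}\big\rangle\le D_Le_{n-2}/e_n.
\]
As $\varphi\le1$ and $\varphi(d)\le\varphi(L)+\mathbf 1_{d\le L}$, formulae
(\ref{LW}) and (\ref{Llog}) give (\ref{g3}).

3) From now on, $\langle\cdot\rangle$ and $\Var$ refer to the probability
measure $e^{-F_\lambda}\sum_n\lambda^nW_n$ on all finite configurations. Then
$\langle n\rangle=\Lambda F_\lambda$ and $\Var n=\Lambda^2F_\lambda$. Since
$e_n\le M^n/n!$, we may differentiate term by term. As in (\ref{Llog}),
\[
\LL F_\lambda\le\frac\kappa2\Lambda F_\lambda+\frac12\sum_k\Var S_k.
\]
To prove (\ref{g1}), it remains to show that $\sum_k\Var S_k\le C\Var n$.

Let $\Pi$ be the orthogonal projection in $\mathcal H$ onto the span of
$k_{x_1},\dots,k_{x_n}$, and let $V=(\xi'-\xi''')/2$. We claim that
\begin{equation}
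S_k=-\tr(\Pi K_{V_k})=-\int V_k\,\pi\,dx,\qquad
\pi(x)=\|\Pi k_x\|_{\mathcal H}^2. \label{trace}
\end{equation}
Indeed, $1-\pi$ is the diagonal of the Green function of
$-\partial_x^2+1/4$ with Dirichlet conditions at the $x_i$. Thus
$\pi=e^{x-x_1}$ for $x<x_1$, $\pi=e^{x_n-x}$ for $x>x_n$, and
\[
\pi(x)=1-\frac{\cosh(d_i/2)-\cosh\big(x-(x_i+x_{i+1})/2\big)}{\sinh(d_i/2)},
\qquad x_i<x<x_{i+1}.
\]
On each of these intervals $\pi'''=\pi'$. At $x_i$ the function $\pi$ is
continuous, $\pi'$ jumps by $-2$, and $\pi''$ jumps by
$\coth(d_i/2)-\coth(d_{i-1}/2)$, where $d_0=d_n=\infty$. Integration by parts
gives
\[
\int(\xi'-\xi''')\pi\,dx=2\sum_i\xi'(x_i)
-\sum_{i<n}\big(\xi(x_{i+1})-\xi(x_i)\big)\big(\coth(d_i/2)-1\big)=-2S,
\]
which is (\ref{trace}).

4) Put $P=\lambda K_m(1+\lambda K_m)^{-1}$. Apply (\ref{Fred}) with
$\mathsf S=1+z\mathsf T$, where $\mathsf T$ is bounded and self-adjoint, and
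divide by $e^{F_\lambda}$. We obtain
\[
\det(1+zP\mathsf T)=\big\langle\det(1+z\Pi\mathsf T)\big\rangle.
\]
The terms of first order in $z$ show that $\langle\Pi\rangle=P$. The terms of
second order then give
\[
\Var\tr(\Pi\mathsf T)=\big\langle\tr\big((\Pi\mathsf T)^2\big)\big\rangle
-\tr\big((P\mathsf T)^2\big)
=\big\langle\tr\big(((\Pi-P)\mathsf T)^2\big)\big\rangle.
\]
For $\mathsf T=1$ this reads $\Var n=\langle\|\Pi-P\|_{HS}^2\rangle$. Now take
$\mathsf T=K_{V_k}$ and sum over $k$. The operator $K_1$ associated with the
density $1$ has norm at most $4$, so
\begin{align*}
\sum_k\Var S_k&=\Big\langle\iint V(x)\cdot V(y)\,
\big((\Pi-P)k_x,k_y\big)_{\mathcal H}^2\,dx\,dy\Big\rangle\\
&\le\sup|V|^2\,\big\langle\tr\big(((\Pi-P)K_1)^2\big)\big\rangle
\le16\sup|V|^2\,\Var n.
\end{align*}
This proves (\ref{g1}). \epf

\end{document}
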